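\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Huygens' principle and vanishing surface diffusion]{Huygens' principle as the limit of vanishing surface diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E40, 35B25, 35F21}
\keywords{surface diffusion, Huygens' principle, eikonal equation, singular limit, entropies, monotonicity formula}

\begin{abstract}
The motion $V=1+\ep\kappa_{ss}$ of plane curves describes a solid that grows by uniform deposition while its boundary relaxes by surface diffusion. For $\ep=0$ corners form in finite time, and the motion can be continued in many ways. The equation has no comparison principle, so the theory of viscosity solutions does not say which continuation is selected as $\ep\to0$.

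We prove that the limit is given by Huygens' principle. For every smooth bounded initial set, the solid at time $t$ converges to the $t$-neighbourhood of that set, with an error $O(\ep^{1/3}\log\frac1\ep)$. The boundary need not be a graph and its corners need not be small. The result holds for classical solutions as long as they exist. It holds for all time for flows with surgery, which we construct, in which the boundary reconnects and droplets of area $O(\ep^{2/3})$ are discarded. The proof rests on a monotonicity formula for an exponentially weighted tilt excess. This follows from a quartic determinant inequality for the eikonal equation, the Gauss--Bonnet theorem, and an estimate for embedded spirals.
\end{abstract}

\maketitle

\section{Introduction}

A planar solid $E(t)$ that grows by uniform deposition, while atoms diffuse along its boundary, obeys the law
\begin{equation}\label{flow}
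V=1+\ep\,\kappa_{ss}\quad\text{on }\partial E(t).
\end{equation}
Here $V$ is the outward normal velocity, $\kappa$ is the curvature (positive for a disc) and $s$ is arclength. The second term is Mullins' surface diffusion \cite{Mu}. Equation \eqref{flow} is the simplest of the geometric models used for the deposition of thin films \cite{BZ}, \cite{AS}. Its two terms balance at the length
\[
\delta:=\ep^{1/3}.
\]

For $\ep=0$ a nonconvex initial set $E_0$ develops corners, and distant parts of its boundary may collide. Huygens' principle continues the motion by
\begin{equation}\label{huygens}
H(t):=\{x\in\R^2:\dist(x,E_0)<t\},\qquad H(0):=E_0 .
\end{equation}
The arrival time of this front is the viscosity solution of the eikonal equation $|\nabla u|=1$. There are many other fronts that move with unit speed almost everywhere. For example, a zigzag whose normals make angles $\pm\beta$ with a fixed direction advances with speed $1/\cos\beta$, however fine it is.

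If $\ep\kappa_{ss}$ is replaced by $-\ep\kappa$, the comparison principle rules out these fronts and the limit is \eqref{huygens}; see \cite{Se}, \cite{BSS}. The \emph{selection problem} for \eqref{flow} asks whether surface diffusion has the same effect. Huygens' construction is used in physics as the large scale description of film growth \cite{TAB}, but to our knowledge it has not been derived from \eqref{flow} beyond the time of the first corner.

The difficulty is that \eqref{flow} is of fourth order. Surface diffusion preserves neither embeddedness \cite{GI} nor the property of being a graph \cite{EM}. Its theory is mostly concerned with short times, with stability of equilibria and with singularities; see \cite{DKS}, \cite{FJM} and the account in \cite{Wh}. For higher order regularizations of mean curvature flow, Bellettini, Mantegazza and Novaga \cite{BMN} proved convergence before the first singular time of the limit.

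The closest results that go past singularities concern scalar conservation laws. Panov \cite{Pa} and De Lellis, Otto and Westdickenberg \cite{DOW} showed that, for a convex flux, a single entropy inequality identifies the entropy solution. This opened the way to fourth order regularizations. Tadmor \cite{Ta} treated vanishing hyperviscosity, assuming that the solutions are uniformly bounded, and Otto and Westdickenberg \cite{OW} treated a thin film regularization. In the language of fronts, the unknown of a conservation law is the slope of a graph. Thus \cite{Ta} corresponds to the small slope approximation of \eqref{flow}, with a bound on the slope taken as a hypothesis.

We solve the selection problem for the geometric equation, with no restriction on the shape of the boundary. By a \emph{smooth set} we mean a bounded open subset of $\R^2$ with smooth boundary, possibly disconnected and possibly with holes. We write $P(E)$ for the perimeter of $E$. A \emph{classical solution} is a smooth family of smooth sets satisfying \eqref{flow}.

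Since $H(t)$ can change topology, we also need solutions that do so. We say that a smooth set $F$ arises from a smooth set $E$ by a \emph{reconnection} if
\begin{equation}\label{reconnect}
\int_{\partial F}a\,ds+\frac1\delta\int_{E\triangle F}a\,dx\le\int_{\partial E}a\,ds
\end{equation}
for every positive function $a$ such that $\log a$ is $\delta^{-1}$-Lipschitz. This allows $F=E$. It also allows any cutting and gluing in a disc of radius $r\ll\delta$ that contains length at least $r$ of $\partial E$, if a fixed fraction of that length is saved. A \emph{surgery} is a reconnection followed by the removal of all components of area less than $K\delta^2$. Here $K$ is an absolute constant, fixed in Theorem \ref{T3}.

A \emph{flow with surgery} is a right continuous family $E(t)$, together with a locally finite set of times $0=t_0<t_1<\dots$, such that:
\begin{itemize}
\item every component of $E_0=E(0)$ has area at least $K\delta^2$;
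\item $E(t)$ is a classical solution between consecutive times $t_j$, and after the last one if there is a last one, and it is smooth up to each $t_j$ from either side;
\item for $j\ge1$, $E(t_j)$ arises from $E(t_j^-)$ by a surgery.
\end{itemize}
For a given $E_0$ the first condition holds as soon as $\ep$ is small. Every classical solution is then a flow with surgery, with no surgery times.

\begin{theorem}\label{T1}
There is an absolute constant $C$ such that every flow with surgery satisfies, for as long as it is defined,
\begin{equation}\label{outer}
E(t)\subset H\big(t+h(t)\big),\qquad h(t):=C\ep^{1/3}\log\Big(2+\frac{t+P(E_0)}{\ep^{1/3}}\Big).
\end{equation}
Moreover, given a smooth set $E_0$ and $T<\infty$, there are $\ep_0,C_1>0$, depending only on $E_0$ and $T$, such that for $\ep<\ep_0$ every flow with surgery starting from $E_0$ satisfies
\begin{equation}\label{rate}
|E(t)\triangle H(t)|+\int_0^t\big|P(E(t'))-P(H(t'))\big|\,dt'\le C_1\,\ep^{1/3}\log\frac1\ep
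\end{equation}
at all times $t\le T$ at which it is defined.
\end{theorem}

The convergence of perimeters shows that no fine zigzags survive in the limit. The power $\ep^{1/3}$ in \eqref{outer} cannot be improved. Indeed, a solution with $\kappa_{ss}>0$ at some point of $\partial E_0$ leaves $H(t)$ at once, and one can rescale it. The next result shows that Theorem \ref{T1} applies for all time, and that the reconnections can be made as fine as we like.

\begin{theorem}\label{T2}
Let $\ep>0$ and $\Lambda\ge1$, and let $E_0$ be a smooth set whose components have area at least $K\delta^2$. There is a classical solution starting from $E_0$ on some interval $[0,t_1]$, $t_1>0$. Any such solution can be continued, with a first surgery at $t_1$, to a flow with surgery on $[0,\infty)$ whose reconnections satisfy \eqref{reconnect} with $\Lambda/\delta$ in place of the coefficient $1/\delta$.
\end{theorem}

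\subsection{Reduction to a monotonicity formula}
Dividing lengths and times by $\delta$ reduces everything to the case $\ep=1$. The inclusion \eqref{outer} says that an empty disc, shrinking with speed about one, stays empty. For second order flows this is comparison with a barrier. We replace comparison by the decay of an integral. For $\lambda\in(0,\frac14]$ let $\ell:=\lambda^{-2}$, $r:=|x|$, and
\begin{equation}\label{weight}
\psi:=-r+\ell\log\Big(1+\frac r\ell\Big),\qquad \nu:=\nabla\psi=-\frac{x}{r+\ell},\qquad a:=e^{\lambda(\psi-t)}.
\end{equation}
With $n$ the outer unit normal, define the weighted tilt excess
\begin{equation}\label{excess}
X(E,t):=\int_{\partial E}a\,(1-n\cdot\nu)\,ds .
\end{equation}

\begin{theorem}\label{T3}
There are absolute constants $\lambda\in(0,\frac14]$ and $K>4\pi$ with the following property. Let $E(t)$ be a classical solution of \eqref{flow} with $\ep=1$. Suppose that $0\notin\overline{E(t)}$ and that every component of $E(t)$ has area at least $K$. Then
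\[
\frac{d}{dt}X(E(t),t)\le-\int_{\partial E(t)}a\Big(\frac12\kappa_s^2+\frac\lambda{48}|n-\nu|^4\Big)ds .
\]
\end{theorem}

Without the weight, \eqref{excess} is a relative entropy in the sense of Dafermos and DiPerna \cite{Da}, \cite{Di}, of the kind used for interfaces by Fischer, Hensel, Laux and Simon \cite{FHLS}. Exponentially weighted energies for travelling fronts go back to Fife and McLeod \cite{FM}. Usually a steep weight produces errors that are quadratic in $n-\nu$. Here the quadratic terms cancel, and what is left is a determinant which has a sign and vanishes to fourth order. Determinants of this kind appear in Tartar's work on conservation laws \cite{Tar}. For the eikonal equation, Lorent and Peng \cite{LP} proved such a quartic bound for the two Jin--Kohn entropies and derived regularity from it. We use the corresponding bound for the entropy of Rivi\`ere and Serfaty \cite{RS}.

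Small droplets are the one obstruction to Theorem \ref{T3}: a very small disc doubles its perimeter almost at once, and its excess grows. This is why the surgeries discard them. We do not know whether Theorem \ref{T1} remains true if such droplets pinch off and are all kept. We also do not know whether the logarithm in \eqref{outer} is needed.

\section{Sketch of the proof}

Let $\ep=1$. The derivative of $X$ is the sum of a growth term, coming from $V=1$ and from the time dependence of $a$, and a diffusion term, coming from $V=\kappa_{ss}$.

\medskip
\emph{Step 1. The growth term has a sign.} If $u$ is a smooth solution of the eikonal equation and $\nabla u=m=(\cos\theta,\sin\theta)$, then $m^\perp+\theta m$ is also curl free. Let $M(\theta)$ be the matrix with rows $m$ and $m^\perp+\theta m$. Then
\begin{equation}\label{Jdef}
\det\big(M(\theta+\beta)-M(\theta)\big)=2(1-\cos\beta)-\beta\sin\beta=:J(\beta),
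\end{equation}
and $J(\beta)$ is comparable to $\beta^4$ for $|\beta|\le\pi$. For a graph, an integration by parts shows that the growth term is about $-\lambda\int aJ(\beta)\,ds$, where $\beta$ is the angle from $\nu$ to $n$. On a general curve this angle can wind without bound, and $J$ changes sign for large arguments. We therefore apply the Gauss--Bonnet theorem to $E\cap B_r$ for every $r$. Because $\partial E$ is embedded, this gives the same formula as an inequality, with $\beta$ the unoriented angle in $[0,\pi]$.

\medskip
\emph{Step 2. The diffusion term.} This term is $-\int a\kappa_s^2$ plus errors that come from differentiating $a$ and $\nu$. The main error is $2\lambda\int a\kappa\kappa_s\,\tau\cdot\nu$, where $\tau$ is the unit tangent. By H\"older's inequality it would be enough to bound $\int a\kappa^4$ by $\int a\kappa_s^2$ and the good terms from Step 1. Such a bound fails on tight spirals, where $\kappa$ is large and almost constant. There, however, $\tau$ rotates, and the error over one turn is governed by the gap between this turn and the next. The turns of an embedded spiral are nested, so the gaps have one sign and their sum telescopes. For small $\lambda$, Steps 1 and 2 give Theorem \ref{T3}.

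\medskip
\emph{Step 3. The outer bound.} Place the origin at distance $R$ from $E_0$. Initially $X$ is about $e^{-\lambda R}$, and surgeries do not increase it. When $E(t)$ first comes near the origin, $X$ is at least of order $e^{-\lambda t}$. Hence $R\le t$, up to a logarithm.

\medskip
\emph{Step 4. Filling the Huygens set.} Surface diffusion conserves area, so the area of $E(t)$ grows at the rate $P(E(t))$. The set $H(t+h)$ is a union of discs of a fixed radius, and so a subset of almost the same area cannot have much smaller perimeter. By Step 3, $E(t)$ is a subset of $H(t+h)$, and Gronwall's lemma shows that it cannot fall behind.

\section{Background}

We write $v^\perp$ for the rotation of $v$ by $\frac\pi2$, and $B_r$ for the open disc of radius $r$ about the origin. On $\Gamma=\partial E$ we set $\tau:=n^\perp$ and let $s$ increase in the direction of $\tau$, so that $n_s=\kappa\tau$ and $\tau_s=-\kappa n$. Unless stated otherwise $\ep=1$, and $C$ denotes an absolute constant, which does not depend on $\lambda$ in Sections \ref{growth}--\ref{proofT3}.

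For a smooth family of sets with normal velocity $V$,
\begin{equation}\label{variation}
\frac d{dt}\int_\Gamma f=\int_\Gamma\big(f_t+(f\kappa+\nabla f\cdot n)V\big),\qquad \frac d{dt}\int_Ef=\int_Ef_t+\int_\Gamma fV .
\end{equation}
In particular, for a classical solution with any $\ep$, having $N$ components $U$,
\begin{equation}\label{arealength}
\frac d{dt}|U|=P(U),\qquad \frac d{dt}P(E)=\int_\Gamma\kappa-\ep\int_\Gamma\kappa_s^2\le2\pi N .
\end{equation}
So in a flow with surgery all components have area at least $K\delta^2$ at all times.

Let $q:=1-|\nu|=\ell/(r+\ell)$. The field $\nu$ is $C^1$ in the plane and smooth away from $0$. The eigenvalues of $D\nu$ are $-q/\ell$ and $-q^2/\ell$, and $|\nabla q|=q^2/\ell$. Hence
\begin{equation}\label{nu}
\nabla a=\lambda a\nu,\quad \|D\nu\|\le\lambda^2q,\quad \dv\nu=-\lambda^2(q+q^2),\quad|\nabla\dv\nu|\le3\lambda^4q^2 .
\end{equation}
On $\Gamma\setminus\{0\}$ let $\beta\in[0,\pi]$ be the angle between $n$ and $\nu$, and let $\zeta:=|n-\nu|$. Then
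\begin{gather}
1-n\cdot\nu=q+|\nu|(1-\cos\beta),\qquad \zeta^2=q^2+2|\nu|(1-\cos\beta),\label{angles}\\
q\le1-n\cdot\nu\le\zeta\le2,\qquad|\tau\cdot\nu|\le\zeta.\label{zeta}
\end{gather}
The two good terms in our estimates are
\[
\D:=\int_\Gamma a\,\kappa_s^2\,ds,\qquad \Q:=\int_\Gamma a\,(\zeta^4+q^2)\,ds .
\]

By the divergence theorem,
\begin{equation}\label{Xdiv}
X=\int_\Gamma a-\int_E\dv(a\nu).
\end{equation}
Since $a_t=-\lambda a$, formula \eqref{variation} gives $\frac d{dt}X=-\lambda X+\int_\Gamma a(\kappa+g)V$, where
\[
g:=\lambda\,\nu\cdot(n-\nu)-\dv\nu .
\]
Inserting $V=1+\kappa_{ss}$ we obtain $\frac d{dt}X=I_1+I_2$, with
\begin{equation}\label{split}
I_1:=\int_\Gamma a\,(\kappa-\dv\nu-\lambda\zeta^2),\qquad I_2:=\int_\Gamma a\,(\kappa+g)\,\kappa_{ss}.
\end{equation}

\section{Estimate of the growth term}\label{growth}

We begin with the quartic lower bound for the determinant \eqref{Jdef}.

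\begin{lemma}\label{LJ}
For $\beta\in[0,\pi]$ we have $J(\beta)\ge\frac13(1-\cos\beta)^2$. Consequently, on $\Gamma\setminus\{0\}$,
\begin{equation}\label{quartic}
\zeta^2-|\nu|\,\beta\sin\beta\ge\tfrac1{24}(\zeta^4+q^2).
\end{equation}
\end{lemma}

\begin{proof}
On $[0,\pi]$ we have $\varphi\ge\sqrt{2(1-\cos\varphi)}\ge\sin\varphi$. Hence
\[
J'(\beta)=\int_0^\beta\varphi\sin\varphi\,d\varphi\ge\tfrac23(1-\cos\beta)\sqrt{2(1-\cos\beta)}\ge\tfrac23(1-\cos\beta)\sin\beta .
\]
As $J(0)=0$, the first claim follows. By \eqref{angles} the left side of \eqref{quartic} equals $q^2+|\nu|J(\beta)$, while $\zeta^4\le2q^2+8|\nu|(1-\cos\beta)^2\le 2q^2+24|\nu|J(\beta)$.
\end{proof}

\begin{lemma}\label{LGB}
Let $E$ be a smooth set with $0\notin\overline E$. Then
\begin{equation}\label{GB}
\int_\Gamma a\kappa\le\int_\Gamma|\nabla a|\,\beta\sin\beta-\int_E\frac{|\nabla a|}{r}+2\pi\sum_U\min_{\overline U}a,
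\end{equation}
where the sum is over the components $U$ of $E$.
\end{lemma}

\begin{proof}
By Sard's theorem, for almost every $r$ the circle $\partial B_r$ meets $\Gamma$ transversally, in an even number $2j\ge0$ of points. These points are the corners of $\Omega:=E\cap B_r$. At a corner the outer normals of the two sides are $n$ and $x/r$, so the exterior angle is $\pi-\beta$. By the Gauss--Bonnet theorem,
\[
\int_{\Gamma\cap B_r}\kappa+\frac{\HH^1(E\cap\partial B_r)}r+\sum_{\Gamma\cap\partial B_r}(\pi-\beta)=2\pi\chi(\Omega),
\]
where $\chi$ is the Euler characteristic.

Every component of $\Omega$ has $\chi\le1$, and is of one of three kinds. Its boundary may contain one of the $j$ arcs of $E\cap\partial B_r$ that end at corners. It may be a component of $E$ whose closure lies in $B_r$; let $N(r)$ be the number of these. Finally, its boundary may contain the whole circle. In the last case it has a hole, because $0\notin\overline E$, and so it has $\chi\le0$. Thus $\chi(\Omega)\le j+N(r)$, and
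\begin{equation}\label{GBr}
\int_{\Gamma\cap B_r}\kappa\le\sum_{\Gamma\cap\partial B_r}\beta-\frac{\HH^1(E\cap\partial B_r)}r+2\pi N(r).
\end{equation}

The function $a$ is radial and decreases to $0$. We multiply \eqref{GBr} by $-\partial_ra=|\nabla a|$ and integrate over $r\in(0,\infty)$. Since $|\partial_sr|=\sin\beta$ on $\Gamma$, Fubini's theorem and the area formula give \eqref{GB}.
\end{proof}

\begin{lemma}\label{LI1}
Let $E$ be a smooth set with $0\notin\overline E$, whose components have area at least $K$. Then
\[
I_1\le\Big(-\frac\lambda{24}+3\lambda^2+\sqrt{\pi/K}\Big)\Q .
\]
\end{lemma}

\begin{proof}
We estimate the last two terms of \eqref{GB}. The field $\lambda^2q\nu=-x/(r+\ell)^2$ has nonpositive divergence, because $r^2/(r+\ell)^2$ is increasing. Also $|\nu|/r=\lambda^2q$. Therefore
\[
\dv(a\lambda^2q\nu)\le\lambda^3aq|\nu|^2\le\lambda^3aq=\frac{|\nabla a|}r,
\]
and so $-\int_E|\nabla a|/r\le-\lambda^2\int_\Gamma aq\,n\cdot\nu$.

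For a component $U$ we have $\int_{\partial U}n\cdot\nu=\int_U\dv\nu\le0$. By \eqref{zeta} this gives $\int_{\partial U}\zeta\ge P(U)$. By Jensen's inequality and the isoperimetric inequality, $\int_{\partial U}\zeta^4\ge P(U)\ge2\sqrt{\pi K}$. Hence
\[
2\pi\sum_U\min_{\overline U}a\le\sqrt{\pi/K}\;\Q .
\]

Inserting these bounds in \eqref{GB}, and using \eqref{nu} and \eqref{split}, we get
\[
I_1\le-\lambda\int_\Gamma a\big(\zeta^2-|\nu|\beta\sin\beta\big)+\lambda^2\int_\Gamma a\,q\,(1+q-n\cdot\nu)+\sqrt{\pi/K}\;\Q .
\]
By \eqref{angles}, $q(1+q-n\cdot\nu)\le2q^2+\frac12q\zeta^2\le3(\zeta^4+q^2)$. We conclude with \eqref{quartic}.
\end{proof}

\section{Estimate of the diffusion term}\label{diffusion}

The aim of this section is the following inequality.

\begin{lemma}\label{Lkey}
For every smooth set $E$ with $0\notin\overline E$,
\begin{equation}\label{key}
\Big|\int_\Gamma a\,\kappa\kappa_s\,\tau\cdot\nu\,ds\Big|\le C\,\D^{1/2}(\D+\Q)^{1/2}.
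\end{equation}
\end{lemma}

We need three lemmas. The first controls the curvature where it is not large.

\begin{lemma}\label{LW}
Let $W:=\min\{1,\kappa^4\}$. On each closed curve of $\Gamma$,
\[
\int aW\,ds\le C\int a\,(\kappa_s^2+\zeta^4+q^2)\,ds.
\]
\end{lemma}

\begin{proof}
Write $W=\phi(\kappa)\kappa$, where $\phi(\kappa)=\kappa^3$ for $|\kappa|\le1$ and $\phi(\kappa)=1/\kappa$ otherwise. Then $\phi$ is Lipschitz, $|\phi|\le W^{3/4}$ and $|\phi'|\le3W^{1/4}$. Since $\kappa=\tau\cdot(n-\nu)_s+\tau\cdot D\nu\,\tau$, integration by parts gives
\begin{align*}
\int aW&=-\int(a\phi\,\tau)_s\cdot(n-\nu)+\int a\phi\;\tau\cdot D\nu\,\tau\\
&\le\int a\big(2W^{3/4}\zeta+3W^{1/4}|\kappa_s|\,\zeta+W^{3/4}q\big).
\end{align*}
Here we used $|a_s|\le a$ and $|\phi\tau_s|=W\le W^{3/4}$. By Young's inequality the right side is at most $\frac12\int aW+C\int a(\kappa_s^2+\zeta^4+q^4)$, and $q\le1$.
\end{proof}

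In the next two lemmas $\gamma$ is a smooth arc with $\kappa>0$, parametrized by the angle $\theta$ of its normal, and a prime denotes $d/d\theta$. Thus $n=(\cos\theta,\sin\theta)$, $n'=\tau$, $\tau'=-n$ and $\gamma'=\tau/\kappa$. We introduce the support function and the gap between successive turns,
\[
p(\theta):=\gamma(\theta)\cdot n(\theta),\qquad d(\theta):=p(\theta+2\pi)-p(\theta).
\]
The gap does not depend on the choice of origin.

\begin{lemma}\label{Lturn}
If $\frac12\kappa(\alpha)\le\kappa\le2\kappa(\alpha)$ on $[\alpha,\alpha+2\pi]$, then
\[
\Big|\tau(\alpha)\cdot\int_\alpha^{\alpha+2\pi}\kappa^2n\,d\theta-2\kappa(\alpha)^3d(\alpha)\Big|\le C\int_\alpha^{\alpha+2\pi}(\kappa')^2d\theta .
\]
\end{lemma}

\begin{proof}
With $\kappa_0:=\kappa(\alpha)$ we have the identity
\[
\kappa^2=3\kappa_0^2-\frac{2\kappa_0^3}\kappa+(\kappa-\kappa_0)^2\Big(1+\frac{2\kappa_0}\kappa\Big).
\]
Multiply it by $\tau(\alpha)\cdot n(\theta)=-n(\alpha)\cdot\tau(\theta)$ and integrate over $[\alpha,\alpha+2\pi]$. The first term gives $0$. The second gives $2\kappa_0^3\,n(\alpha)\cdot\int\gamma'=2\kappa_0^3d(\alpha)$. For the third we use $(\kappa-\kappa_0)^2\le2\pi\int(\kappa')^2$.
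\end{proof}

\begin{lemma}\label{Lspiral}
There is an absolute constant $\eta\in(0,\frac14)$ with the following property. Let $I=[\theta_0,\theta_1]$, and let $\gamma$ be defined and injective on $[\theta_0-4\pi,\theta_1+4\pi]$. Suppose that
\begin{equation}\label{slow}
|\kappa(\tilde\theta)-\kappa(\theta)|\le\eta\,\kappa(\theta)\quad\text{whenever }\theta\in I,\ |\tilde\theta-\theta|\le4\pi .
\end{equation}
Then there is an endpoint $\theta_*$ of $I$ such that
\begin{equation}\label{nested}
\kappa(\theta)\le C\kappa(\theta_*),\qquad|\gamma(\theta)-\gamma(\theta_*)|\le\frac C{\kappa(\theta)}\qquad\text{for }\theta\in I,
\end{equation}
and
\begin{equation}\label{spiral}
\Big|\int_I\kappa\kappa'\,\tau\,d\theta\Big|\le C\kappa(\theta_*)^2+C\int_I(\kappa')^2d\theta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. The gap $d$ has no zero in $[\theta_0-3\pi,\theta_1+\pi]$.}

Fix $\theta$ in this interval. After a translation and a dilation we have $\kappa(\theta)=1$ and $\gamma(\theta)=n(\theta)$. By \eqref{slow}, $\gamma$ is then $C\eta$-close in $C^1$ to $n$ on $[\theta-1,\theta+2\pi+1]$. For small $\eta$ this part of $\gamma$ is a polar graph $\varrho(\varphi)(\cos\varphi,\sin\varphi)$, and the polar angle $\varphi$ differs from the normal angle by at most $C\eta$. Since $\gamma$ is injective, $\varrho(\varphi+2\pi)-\varrho(\varphi)$ has a strict constant sign for $|\varphi-\theta|\le\frac12$.

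Suppose this sign is negative. Then $\gamma(\theta+2\pi)=\mu\gamma(\tilde\theta)$ with $0<\mu<1$ and $|\tilde\theta-\theta|\le C\eta$. The function $\gamma(\cdot)\cdot n(\theta)$ is positive at $\tilde\theta$, and on $[\theta-1,\theta+1]$ it is largest at $\theta$. Hence
\[
p(\theta+2\pi)=\mu\,\gamma(\tilde\theta)\cdot n(\theta)<p(\theta).
\]
If the sign is positive, we exchange the roles of the two turns and obtain $p(\theta)<p(\theta+2\pi)$. This proves Step 1.

Reflecting $\gamma$ in the horizontal axis and reversing its orientation replaces $I$ by $-I$ and $d(\theta)$ by $-d(-\theta-2\pi)$. So we may assume that $d<0$ on $[\theta_0-3\pi,\theta_1+\pi]$. We take $\theta_*:=\theta_1$, write $\kappa_*:=\kappa(\theta_1)$, and put the origin at $\gamma(\theta_1)$.

\medskip
\emph{Step 2. Proof of \eqref{nested}.}

For $\theta\in[\theta_0,\theta_1+2\pi]$ the width
\[
w(\theta):=p(\theta)+p(\theta+\pi)=\int_0^\pi\frac{\sin\varphi}{\kappa(\theta+\varphi)}\,d\varphi
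\]
is comparable to $1/\kappa(\theta)$, by \eqref{slow}. Given $\theta\in[\theta_0,\theta_1+\frac\pi2]$, choose an integer $j\ge0$ with $\bar\theta:=\theta+2\pi j\in[\theta_1,\theta_1+2\pi)$. As $d<0$,
\[
p(\theta)\ge p(\bar\theta),\qquad p(\theta+\pi)\ge p(\bar\theta+\pi).
\]
Adding these gives $w(\theta)\ge w(\bar\theta)$, and so $\kappa(\theta)\le C\kappa_*$. Moreover $|\gamma|\le C/\kappa_*$ on $[\theta_1,\theta_1+3\pi]$. Thus $p(\theta)$ and $p(\theta+\pi)$ are both at least $-C/\kappa_*$, and their sum is at most $C/\kappa(\theta)$. It follows that
\begin{equation}\label{pbound}
|p(\theta)|\le C/\kappa(\theta)\qquad\text{for }\theta\in[\theta_0,\theta_1+\tfrac\pi2].
\end{equation}
For $\theta\in I$ we have $|\gamma(\theta)\cdot\tau(\theta)-p(\theta+\frac\pi2)|\le|\gamma(\theta)-\gamma(\theta+\frac\pi2)|\le C/\kappa(\theta)$. Together with \eqref{pbound}, this bounds both components of $\gamma(\theta)$, and \eqref{nested} follows.

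\medskip
\emph{Step 3. Proof of \eqref{spiral}.}

Integrating by parts, $2\int_I\kappa\kappa'\tau=[\kappa^2\tau]_{\theta_0}^{\theta_1}+\int_I\kappa^2n$. The boundary terms are bounded by $C\kappa_*^2$. Fix a unit vector $v$ and cut $I$ at the points where $\tau=v$. This gives consecutive full turns $[\alpha_j,\alpha_j+2\pi]$ and at most two shorter pieces, which contribute at most $C\kappa_*^2$. By Lemma \ref{Lturn},
\[
\Big|v\cdot\int_I\kappa\kappa'\tau\Big|\le C\kappa_*^2+C\int_I(\kappa')^2+\sum_j\kappa(\alpha_j)^3|d(\alpha_j)| .
\]
For an integer $i$, consider the indices $j$ with $2^i\le\kappa(\alpha_j)<2^{i+1}$. If there are any, let $j_1$ be the first and $j_2$ the last. All gaps are negative, so the sum of $|d(\alpha_j)|$ over these indices is at most
\[
\sum_{j=j_1}^{j_2}|d(\alpha_j)|=p(\alpha_{j_1})-p(\alpha_{j_2}+2\pi)\le C2^{-i},
\]
by \eqref{pbound} and \eqref{slow}. Therefore $\sum_j\kappa(\alpha_j)^3|d(\alpha_j)|\le C\sum_{2^i\le C\kappa_*}4^i\le C\kappa_*^2$.
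\end{proof}

\begin{proof}[Proof of Lemma \ref{Lkey}]
By the Cauchy--Schwarz inequality it suffices to treat one closed curve $\gamma$ of $\Gamma$, with $\D$ and $\Q$ taken over that curve. Note that $\kappa\kappa_s\tau$ does not depend on the orientation of the curve.

\medskip
\emph{Step 1. The set where the curvature is large and slowly varying.}

Let $k:=\max\{1,|\kappa|\}$, and parametrize $\gamma$ periodically by $\sigma\in\R$, where $d\sigma=k\,ds$. Let $m(\sigma)$ be the integral of $\kappa_s^2\,ds$ over the parameter interval $[\sigma-5\pi,\sigma+5\pi]$. Since $\log a$ is $1$-Lipschitz in $\sigma$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int a\,m\,d\sigma\le C\D ,
\end{equation}
where the integral is over one period. Define the open set
\[
G:=\big\{\sigma:\ k(\sigma)>2,\text{ and }|k(\tilde\sigma)-k(\sigma)|<\eta k(\sigma)\text{ whenever }|\tilde\sigma-\sigma|\le4\pi\big\}.
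\]
We claim that
\begin{equation}\label{bad}
k(\sigma_0)^3\le C\,m(\sigma)\qquad\text{if }\sigma_0\notin G,\ k(\sigma_0)>2,\ |\sigma-\sigma_0|\le1 .
\end{equation}
Indeed, there is $\tilde\sigma$ within $4\pi$ of $\sigma_0$ with $|k(\tilde\sigma)-k(\sigma_0)|\ge\eta k(\sigma_0)$. Integrating between these two points,
\[
\eta\,k(\sigma_0)^{3/2}\le|k(\tilde\sigma)^{3/2}-k(\sigma_0)^{3/2}|\le\tfrac32\int k^{1/2}|\kappa_s|\,ds\le\tfrac32\big(4\pi\,m(\sigma)\big)^{1/2}.
\]

We will also freeze the weight. Suppose that on an arc $I$ we have $|\kappa|\ge1$ and $|\gamma-z|\le C/|\kappa|$ for some point $z$. On $I$ the weight $a$ is then comparable to $a(z)$, and $W=1$. By \eqref{nu}, $|a\nu-(a\nu)(z)|\le Ca/|\kappa|$ on $I$. Hence
\begin{equation}\label{freeze}
\Big|\int_Ia\kappa\kappa_s\,\tau\cdot\nu\,ds\Big|\le a(z)\Big|\int_I\kappa\kappa_s\tau\,ds\Big|+C\int_Ia\,|\kappa_s|\,W^{1/2}ds .
\end{equation}
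On such an arc, suitably oriented, $\sigma$ is the normal angle up to a constant, and $(\kappa')^2d\theta\le\kappa_s^2\,ds$.

\medskip
\emph{Step 2. Small round curves.}

Suppose that $|\kappa|>1$ everywhere and $G\neq\emptyset$. Then $\gamma$, being embedded, is convex and has period $2\pi$. Its curvature varies by a factor less than $2$, so its diameter is at most $C/|\kappa|$. Its gap $d$ vanishes identically. Lemma \ref{Lturn}, applied for all $\alpha$, gives
\[
\Big|\int\kappa\kappa_s\tau\,ds\Big|=\frac12\Big|\int\kappa^2n\,d\theta\Big|\le C\int\kappa_s^2\,ds .
\]
Now \eqref{key} follows from \eqref{freeze} and Lemma \ref{LW}.

\medskip
\emph{Step 3. Coils.}

In the remaining case, either $G$ is empty or $|\kappa|\le1$ somewhere. At points within distance $4\pi$ of $\overline G$ we have $|\kappa|>1$. So every component $I$ of $G$ is a bounded interval, whose closed $4\pi$-neighbourhood is shorter than a period. On this neighbourhood $\gamma$ is injective. Thus Lemma \ref{Lspiral} applies to $\overline I$ and provides an endpoint $\sigma_*\notin G$.

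Call $I$ a \emph{coil} if its length in $\sigma$ is at least $1$ and $k(\sigma_*)>2$. For a coil, we integrate \eqref{bad} over the unit subinterval of $I$ next to $\sigma_*$, and find
\[
a(\gamma(\sigma_*))\,k(\sigma_*)^2\le C\int_Ia\,m\,d\sigma .
\]
By \eqref{nested} we can use \eqref{freeze} with $z=\gamma(\sigma_*)$. With \eqref{spiral} this yields
\[
\Big|\int_Ia\kappa\kappa_s\,\tau\cdot\nu\,ds\Big|\le C\int_Ia\,m\,d\sigma+C\int_Ia\big(\kappa_s^2+|\kappa_s|W^{1/2}\big)ds .
\]
The coils are disjoint. By \eqref{fubini} and Lemma \ref{LW}, their total contribution over one period is at most $C\D^{1/2}(\D+\Q)^{1/2}$.

\medskip
\emph{Step 4. The rest of the curve.}

Let $S$ be the complement of the coils. At each $\sigma\in S$ we have $k\le C$ or $k^3\le Cm$. If $\sigma\notin G$ this is \eqref{bad}. If $\sigma$ lies in a component of $G$ of length less than $1$, then $k(\sigma)\le2k(\sigma_0)$ for an endpoint $\sigma_0$ of that component, and either $k(\sigma_0)\le2$ or \eqref{bad} applies. If $\sigma$ lies in a component with $k(\sigma_*)\le2$, then $k(\sigma)\le C$ by \eqref{nested}.

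It follows that $\kappa^4ds\le CW\,ds+Cm\,d\sigma$ on $S$. So $\int_Sa\kappa^4ds\le C(\D+\Q)$, by Lemma \ref{LW} and \eqref{fubini}. Finally, \eqref{zeta} and H\"older's inequality give
\[
\int_Sa\,|\kappa\kappa_s\,\tau\cdot\nu|\,ds\le\D^{1/2}\Big(\int_Sa\kappa^4ds\Big)^{1/4}\Q^{1/4}\le C\D^{1/2}(\D+\Q)^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{proofT3}

Along $\Gamma$ we have $a_s=\lambda a\,\tau\cdot\nu$ and
\[
g_s=\lambda\kappa\,\tau\cdot\nu+\lambda(D\nu\,\tau)\cdot(n-2\nu)-\tau\cdot\nabla\dv\nu .
\]
Integrating by parts in \eqref{split}, we find
\[
I_2=-\D-2\lambda\int_\Gamma a\kappa\kappa_s\,\tau\cdot\nu-\int_\Gamma a\kappa_sZ,
\]
where
\[
Z:=\lambda(D\nu\,\tau)\cdot(n-2\nu)-\tau\cdot\nabla\dv\nu+\lambda(\tau\cdot\nu)\,g .
\]
By \eqref{nu} and \eqref{zeta}, $|g|\le\lambda\zeta+2\lambda^2q$, and so $|Z|\le10\lambda^2(\zeta^2+q)$. By Lemma \ref{Lkey} and the Cauchy--Schwarz inequality there is an absolute constant $C_0$, independent of $\lambda$, such that
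\[
I_2\le-\D+C_0\lambda\,\D^{1/2}(\D+\Q)^{1/2}\le-\tfrac34\D+C_0^2\lambda^2(\D+\Q).
\]
Together with Lemma \ref{LI1} this gives
\[
\frac{dX}{dt}\le-\Big(\frac34-C_0^2\lambda^2\Big)\D-\Big(\frac\lambda{24}-(3+C_0^2)\lambda^2-\sqrt{\pi/K}\Big)\Q .
\]
We now fix $\lambda$ and $K$ by $(3+C_0^2)\lambda=\frac1{96}$ and $\sqrt{\pi/K}=\frac\lambda{96}$. Then $\lambda\le\frac14$, $K>4\pi$, and $\frac{dX}{dt}\le-\frac12\D-\frac\lambda{48}\Q$. \qed

\section{Proof of Theorem \ref{T2}}

For $\mu\in(0,1]$, call a smooth set \emph{$\mu$-regular} if its perimeter and $|\kappa|$ are at most $1/\mu$, and
\begin{equation}\label{chordarc}
|x-y|\ge\mu\min\{1,d_\Gamma(x,y)\}\qquad\text{for all }x,y\in\Gamma .
\end{equation}
Here $d_\Gamma$ is the distance along $\Gamma$, which is infinite between different curves. By Lemma \ref{Llife} in the Appendix, the classical solution starting from a $\mu$-regular set exists for a time that depends only on $\mu$. To restore regularity we minimize perimeter with an $L^1$ penalty, as in the model of Chan and Esedo\=glu \cite{CE}.

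We use the following standard fact. Let $F\subset\R^2$ be bounded, and suppose that $P(F)\le P(G)+\Lambda'|F\triangle G|$ for all sets $G$. Then, up to a null set, $F$ is an open set bounded by finitely many disjoint closed $C^{1,1}$ curves with $|\kappa|\le\Lambda'$. Moreover, for an absolute constant $c>0$, in every disc of radius $c/\Lambda'$ centred on $\partial F$ the boundary is a single graph of slope at most $1$. This is the regularity theory for almost minimizers of perimeter \cite[Chapters 21--28]{Ma}. The radius is uniform by compactness and the small excess theorem, since the only nontrivial entire perimeter minimizers in the plane are half-planes.

\begin{lemma}\label{Lreg}
Given $\Lambda\ge1$ and $L>0$ there is $\mu>0$ with the following property. For every smooth set $E$ with $P(E)\le L$ there is a $\mu$-regular set $F$, possibly empty, such that
\begin{equation}\label{fine}
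\int_{\partial F}b+\Lambda\int_{E\triangle F}b\le\int_{\partial E}b
\end{equation}
for every positive function $b$ such that $\log b$ is $1$-Lipschitz.
\end{lemma}

\begin{proof}
Let $\Lambda':=\Lambda+2$, and let $F_0$ minimize $P(F)+\Lambda'|F\triangle E|$. Intersecting with a disc that contains $E$ does not increase this functional, so a bounded minimizer exists. We have $P(F_0)\le L$, and the fact just quoted applies to $F_0$.

Let $b$ be smooth and $A:=\{b>y\}$. For almost every $y>0$, comparison of $F_0$ with $(E\cap A)\cup(F_0\setminus A)$ gives
\[
\HH^1(\partial F_0\cap A)+\Lambda'|(E\triangle F_0)\cap A|\le\HH^1(\partial E\cap A)+\HH^1\big((E\triangle F_0)\cap\partial A\big).
\]
We integrate in $y$. By the coarea formula the last term gives $\int_{E\triangle F_0}|\nabla b|\le\int_{E\triangle F_0}b$. Hence
\begin{equation}\label{slack}
\int_{\partial F_0}b+(\Lambda+1)\int_{E\triangle F_0}b\le\int_{\partial E}b .
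\end{equation}
By mollifying $\log b$, we see that this holds for all $b$ as in the statement.

If $|E\triangle F_0|=0$, we take $F:=E$. Otherwise, mollify the arclength parametrizations of the curves of $\partial F_0$. This gives smooth sets $F$ that converge to $F_0$ in $C^1$. They eventually satisfy $|\kappa|\le2\Lambda'$, and \eqref{chordarc} with a constant that depends only on $\Lambda$. Normalize $b(0)=1$. On bounded sets the weights $b$ are then uniformly Lipschitz, and bounded above and below. So the left side of \eqref{fine} converges to its value at $F_0$ uniformly in $b$, while $\int_{E\triangle F_0}b$ is bounded away from $0$. By \eqref{slack}, inequality \eqref{fine} holds once $F$ is close enough to $F_0$. Taking $b=1$ shows that $P(F)\le L$.
\end{proof}

\subsection*{Proof of Theorem \ref{T2} completed}
Let $\ep=1$. Every smooth set is $\mu$-regular for some $\mu$, so Lemma \ref{Llife} gives a classical solution starting from $E_0$. From the time $t_1$ on we repeat three operations. We reconnect by Lemma \ref{Lreg}. We remove the components of area less than $K$, which preserves $\mu$-regularity. We then run the classical solution for the time given by Lemma \ref{Llife}.

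Surgeries do not increase the perimeter. Every component has perimeter at least $2\sqrt{\pi K}>2\pi$, so \eqref{arealength} gives $P(E(t))\le P(E_0)e^t$. For each integer $j$ we can therefore use the same $\mu$ at all surgery times in $[j,j+1)$. Hence these times do not accumulate. \qed

\section{Proof of Theorem \ref{T1}}

We first check that surgeries are compatible with the monotonicity formula.

\begin{lemma}\label{Lsurg}
Let $\ep=1$, and let $E^+$ arise from $E^-$ by a surgery. Then
\[
X(E^+,t)+\frac12\int_{E^+\setminus E^-}a\le X(E^-,t).
\]
\end{lemma}

\begin{proof}
Let $F$ be the set obtained from $E^-$ by the reconnection. The function $\log a$ is $1$-Lipschitz, and $|\dv(a\nu)|\le(\lambda+2\lambda^2)a\le\frac12a$. By \eqref{Xdiv} and \eqref{reconnect}, $X(F,t)+\frac12\int_{F\triangle E^-}a\le X(E^-,t)$. Removing components of $F$ does not increase $X$, since its integrand is nonnegative.
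\end{proof}

\subsection*{Proof of \eqref{outer}}
The statement is invariant under scaling, so let $\ep=1$. Take as origin any point with $R:=\dist(0,E_0)>2$, and write $X(t):=X(E(t),t)$. Since $\psi$ is a decreasing function of $r$, we have $X(0)\le2P(E_0)e^{\lambda\psi(R)}$. We claim that $0\notin E(t)$ whenever
\begin{equation}\label{far}
8P(E_0)\,e^{\lambda\psi(R)}<e^{-\lambda t}.
\end{equation}

Suppose not, and let $t_*\in(0,t]$ be the first time at which the closure of $E(\cdot)$ meets $\overline{B_1}$. By Theorem \ref{T3} and Lemma \ref{Lsurg}, $X$ is nonincreasing on $[0,t_*]$. So $X<\frac14e^{-\lambda t_*}$ on this interval. In $B_2$, at time $t_*$, we have $a\ge\frac12e^{-\lambda t_*}$ and $1-n\cdot\nu\ge q\ge\frac12$. Also $E(t_*^-)\cap B_1=\emptyset$. Using Lemma \ref{Lsurg} again if $t_*$ is a surgery time, we obtain for $E:=E(t_*)$
\begin{equation}\label{small}
\HH^1(\partial E\cap B_2)<1,\qquad|E\cap B_1|<1 .
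\end{equation}

By the first inequality, some circle $\partial B_r$ with $1<r<2$ misses $\partial E$. If this circle lies outside $E$, then a component of $E$ is contained in $B_r$. This is impossible, as $K>4\pi$. If the circle lies in $E$, then $B_r\setminus E$ has perimeter less than $1$, and hence area less than $\frac1{4\pi}$. This contradicts the second inequality in \eqref{small}. The claim is proved.

Thus if a point of $E(t)$ has distance $R>2$ from $E_0$, then \eqref{far} fails, that is,
\[
R\le t+\ell\log(1+R/\ell)+\lambda^{-1}\log\big(8P(E_0)\big).
\]
Recall that $\lambda$ and $\ell$ are now absolute constants. Since $\ell\log(1+R/\ell)\le\frac R2+\ell$, we first get $R\le C(1+t+P(E_0))$. Inserting this in the logarithm gives \eqref{outer}. \qed

\subsection*{Proof of Theorem \ref{T1} completed}
We return to the original variables, and let $C$ depend on $E_0$ and $T$. Let $h:=h(T)$. For small $\ep$ we have $\delta\le h\le C\delta\log\frac1\ep\le1$. By \eqref{outer}, $E(t)\subset H(t+h)$ for $t\le T$. We estimate
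\[
A(t):=|H(t+h)\setminus E(t)|=|H(t+h)|-|E(t)| .
\]

\emph{Step 1. The Huygens sets.} The smooth set $E_0$ is a union of open discs of some radius $r_0>0$, and hence so is every $H(t)$. Lemma \ref{Ldiscs} in the Appendix, applied to $E_0\subset H(t)$, shows that $P(H(t))\le C$ for $t\le T+1$. By the coarea formula,
\begin{equation}\label{Harea}
|H(t_2)|-|H(t_1)|=\int_{t_1}^{t_2}P(H(t))\,dt\le C(t_2-t_1)
\end{equation}
for $0\le t_1\le t_2\le T+1$. In particular $A(0)\le Ch$.

\medskip
\emph{Step 2. A lower bound for the perimeter.} Let $\rho:=\delta\sqrt{K/4\pi}\ge\delta$. By the isoperimetric inequality every component $U$ of $E(t)$ has $P(U)\ge4\pi\rho$. Call $U$ \emph{minor} if $|U|\le\pi r_0^2/16$. In this case the isoperimetric inequality also gives $2|U|/r_0\le\frac14P(U)$. Let $N_1(t)$ be the number of minor components. There are at most $C$ other components, since all of them lie in $H(T+1)$.

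We apply Lemma \ref{Ldiscs} to $H(t+h)$ and to the set $E(t)$ with its minor components removed. This gives
\begin{equation}\label{fbound}
\begin{split}
f(t):=P(H(t+h))-P(E(t))&\le\frac2{r_0}A(t)-\sum_{U\text{ minor}}\Big(P(U)-\frac{2|U|}{r_0}\Big)\\
&\le\frac2{r_0}A(t)-3\pi\rho N_1(t).
\end{split}
\end{equation}

\emph{Step 3. The area changed by surgeries.} By \eqref{reconnect} with $a=1$, a reconnection changes the area by at most $\delta$ times the perimeter that it removes. A discarded component $U$ has $|U|<K\delta^2$, and so $|U|\le\rho P(U)$. Thus a surgery changes the area by at most $\rho$ times the perimeter that it removes. By \eqref{arealength}, the total perimeter removed up to time $t$ is at most $C+2\pi\int_0^tN_1$. Using \eqref{arealength} and \eqref{Harea} between surgeries, we obtain
\begin{equation}\label{balance}
\Big|A(t)-A(0)-\int_0^tf\Big|\le C\rho+2\pi\rho\int_0^tN_1 .
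\end{equation}

\emph{Step 4. Conclusion.} From \eqref{fbound} and \eqref{balance},
\[
A(t)+\pi\rho\int_0^tN_1\le Ch+\frac2{r_0}\int_0^tA .
\]
By Gronwall's lemma, $A(t)+\rho\int_0^tN_1\le Ch$. Both $E(t)$ and $H(t)$ lie in $H(t+h)$, so by \eqref{Harea}
\[
|E(t)\triangle H(t)|\le A(t)+|H(t+h)\setminus H(t)|\le Ch .
\]

Next, \eqref{fbound} gives $f\le Ch$, and \eqref{balance} gives $|\int_0^tf|\le Ch$. Since $|f|=2\max\{f,0\}-f$, we get $\int_0^t|f|\le Ch$. The function $f_1(t):=P(H(t+h))-P(H(t))$ satisfies the same two bounds, by Lemma \ref{Ldiscs} and \eqref{Harea}. So $\int_0^t|f_1|\le Ch$ as well. As $P(E(t))-P(H(t))=f_1(t)-f(t)$, this proves \eqref{rate}. \qed

\section{Appendix: Two auxiliary results}

The arguments in this section are standard. We include them in the form that we need.

\begin{lemma}\label{Ldiscs}
Let $H$ be a bounded union of open discs of radius $r_0$, and let $E\subset H$ have finite perimeter. Then $P(H)\le P(E)+\frac2{r_0}|H\setminus E|$.
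\end{lemma}

\begin{proof}
Let $\Phi(G):=P(G)-2|G|/r_0$, and let $B$ be a disc of radius $r_0$. Then $\Phi(B)=0$. By the isoperimetric inequality, $\Phi\ge0$ on subsets of $B$. Since perimeter is submodular,
\[
\Phi(G\cup B)\le\Phi(G)+\Phi(B)-\Phi(G\cap B)\le\Phi(G)
\]
for every bounded $G$ of finite perimeter. The set $H$ is a countable union of such discs. We add them to $E$ one at a time, and use the lower semicontinuity of perimeter, to get $\Phi(H)\le\Phi(E)$.
\end{proof}

The second lemma adapts the estimates of Dziuk, Kuwert and Sch\"atzle \cite{DKS} to the presence of the growth term.

\begin{lemma}\label{Llife}
Let $\ep=1$. For every $\mu\in(0,1]$ there is $t_\mu>0$ such that a classical solution starting from any $\mu$-regular set exists on $[0,t_\mu]$.
\end{lemma}

\begin{proof}
We move each boundary curve separately, as an immersed curve. In normal graph coordinates \eqref{flow} is a quasilinear parabolic equation of order four, so smooth initial curves give smooth solutions for a short time \cite{MM}. We have $\kappa_t=-\partial_s^4\kappa-\kappa^2\kappa_{ss}-\kappa^2$ and $\partial_t\,ds=\kappa V\,ds$. Hence, for $j\ge0$,
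\[
\frac d{dt}\int(\partial_s^j\kappa)^2+2\int(\partial_s^{j+2}\kappa)^2=\int\Pi_j .
\]
Here $\Pi_j$ is a linear combination of products of four factors $\partial_s^i\kappa$ with $2j+2$ derivatives in all, and of products of three factors with $2j$ derivatives in all. After an integration by parts, no factor has order greater than $j+1$.

Let $y:=\int\kappa^2$. The length $L$ of the curve satisfies $4\pi^2/y\le L\le\mu^{-1}+2\pi t$. We use the interpolation inequality of \cite[Proposition 2.5]{DKS}: if a product $\Pi$ has $p\ge2$ factors, each of order less than $l$, and $i$ derivatives in all, with $i+\frac p2<2l+1$, then for every $\vartheta>0$
\[
\int|\Pi|\le\vartheta\int(\partial_s^l\kappa)^2+C,
\]
where $C$ depends only on $\Pi$, $l$, $\vartheta$ and upper bounds for $y$ and $1/L$. With $l=j+2$ this gives
\[
\frac d{dt}\int(\partial_s^j\kappa)^2+\int(\partial_s^{j+2}\kappa)^2\le C_j(y),
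\]
for some nondecreasing functions $C_j$. The case $j=0$ bounds $y$ and $\iint V^2$ on a time interval that depends only on $\mu$, for as long as the solution exists. The other cases then bound all derivatives of $\kappa$. So the immersed solution exists on the whole of this interval.

It remains to check embeddedness. Parametrize each curve with constant speed by $\gamma(\cdot,t):\R/\mathbb Z\to\R^2$, with $\gamma(0,t)$ moving in the normal direction. The tangential velocity is then at most $2\int|\kappa V|\le2y^{1/2}\|V\|_{L^2}$. So $\|\gamma(t)-\gamma(0)\|_{L^2}\le C(\mu)t^{1/2}$, while $\|\gamma(t)-\gamma(0)\|_{H^2}\le C(\mu)$. By interpolation, $\|\gamma(t)-\gamma(0)\|_{C^1}\le C(\mu)t^{1/8}$. In view of \eqref{chordarc}, the curves stay embedded and disjoint for a time that depends only on $\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D. Adalsteinsson, J. A. Sethian. \emph{A level set approach to a unified model for etching, deposition, and lithography III.} J. Comput. Phys. 138 (1997), 193--223.

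\bibitem{BZ} G. S. Bales, A. Zangwill. \emph{Macroscopic model for columnar growth of amorphous films by sputter deposition.} J. Vac. Sci. Technol. A 9 (1991), 145--149.

\bibitem{BSS} G. Barles, H. M. Soner, P. E. Souganidis. \emph{Front propagation and phase field theory.} SIAM J. Control Optim. 31 (1993), 439--469.

\bibitem{BMN} G. Bellettini, C. Mantegazza, M. Novaga. \emph{Singular perturbations of mean curvature flow.} J. Differential Geom. 75 (2007), 403--431.

\bibitem{CE} T. F. Chan, S. Esedo\=glu. \emph{Aspects of total variation regularized $L^1$ function approximation.} SIAM J. Appl. Math. 65 (2005), 1817--1837.

\bibitem{Da} C. M. Dafermos. \emph{The second law of thermodynamics and stability.} Arch. Rational Mech. Anal. 70 (1979), 167--179.

\bibitem{DOW} C. De Lellis, F. Otto, M. Westdickenberg. \emph{Minimal entropy conditions for Burgers equation.} Quart. Appl. Math. 62 (2004), 687--700.

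\bibitem{Di} R. J. DiPerna. \emph{Uniqueness of solutions to hyperbolic conservation laws.} Indiana Univ. Math. J. 28 (1979), 137--188.

\bibitem{DKS} G. Dziuk, E. Kuwert, R. Sch\"atzle. \emph{Evolution of elastic curves in $\R^n$: existence and computation.} SIAM J. Math. Anal. 33 (2002), 1228--1245.

\bibitem{EM} C. M. Elliott, S. Maier-Paape. \emph{Losing a graph with surface diffusion.} Hokkaido Math. J. 30 (2001), 297--305.

\bibitem{FM} P. C. Fife, J. B. McLeod. \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions.} Arch. Rational Mech. Anal. 65 (1977), 335--361.

\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux, T. M. Simon. \emph{The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions.} arXiv:2003.05478.

\bibitem{FJM} N. Fusco, V. Julin, M. Morini. \emph{The surface diffusion flow with elasticity in the plane.} Comm. Math. Phys. 362 (2018), 571--607.

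\bibitem{GI} Y. Giga, K. Ito. \emph{On pinching of curves moved by surface diffusion.} Commun. Appl. Anal. 2 (1998), 393--405.

\bibitem{LP} A. Lorent, G. Peng. \emph{Regularity of the eikonal equation with two vanishing entropies.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 481--516.

\bibitem{Ma} F. Maggi. \emph{Sets of finite perimeter and geometric variational problems.} Cambridge University Press, 2012.

\bibitem{MM} C. Mantegazza, L. Martinazzi. \emph{A note on quasilinear parabolic equations on manifolds.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012), 857--874.

\bibitem{Mu} W. W. Mullins. \emph{Theory of thermal grooving.} J. Appl. Phys. 28 (1957), 333--339.

\bibitem{OW} F. Otto, M. Westdickenberg. \emph{Convergence of thin film approximation for a scalar conservation law.} J. Hyperbolic Differ. Equ. 2 (2005), 183--199.

\bibitem{Pa} E. Yu. Panov. \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy.} Math. Notes 55 (1994), 517--525.

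\bibitem{RS} T. Rivi\`ere, S. Serfaty. \emph{Limiting domain wall energy for a problem related to micromagnetics.} Comm. Pure Appl. Math. 54 (2001), 294--338.

\bibitem{Se} J. A. Sethian. \emph{Curvature and the evolution of fronts.} Comm. Math. Phys. 101 (1985), 487--499.

\bibitem{Ta} E. Tadmor. \emph{Burgers' equation with vanishing hyper-viscosity.} Commun. Math. Sci. 2 (2004), 317--324.

\bibitem{TAB} C. Tang, S. Alexander, R. Bruinsma. \emph{Scaling theory for the growth of amorphous films.} Phys. Rev. Lett. 64 (1990), 772--775.

\bibitem{Tar} L. Tartar. \emph{Compensated compactness and applications to partial differential equations.} Nonlinear analysis and mechanics: Heriot-Watt Symposium, Vol. IV, Pitman, 1979, 136--212.

\bibitem{Wh} G. Wheeler. \emph{Pinchoff by surface diffusion.} arXiv:2608.21882.

\end{thebibliography}

\end{document}
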